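\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\cx}{cx}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title{Behrend's exponent for long invariant equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\eps>0$ and every translation-invariant linear equation in sufficiently many variables, a subset of $\{1,\dots,N\}$ with no solution in distinct integers has size at most $e^{-(\log N)^{1/2-\eps}}N$ once $N$ is large. Behrend's construction shows that $1/2$ cannot be replaced by any larger number.
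\end{abstract}

\section{Introduction}

Given non-zero integers $c_1,\dots,c_s$ with sum zero, the equation
\[c_1x_1+\dots+c_sx_s=0\]
is said to be invariant. This paper concerns the size $R(N)$ of the largest subset of $[N]=\{1,\dots,N\}$ in which such an equation has no solution with $x_1,\dots,x_s$ distinct.

Roth's method~\cite{Ro} shows that $R(N)=o(N)$ whenever $s\geq3$. The first bounds of the form
\[R(N)\leq e^{-c(\log N)^{\beta}}N\]
were proved by Schoen and Shkredov~\cite{SSh} for equations in six or more variables, using Sanders' work~\cite{Sa} on the Bogolyubov--Ruzsa lemma. Schoen and Sisask~\cite{SSi} brought the number of variables down to four and Kelley and Meka~\cite{KM} reached three-term progressions. Raghavan~\cite{Ra3} has since improved the bound for progressions, while Ko\'sciuszko~\cite{Ko} has studied what can be gained by taking $s$ large. None of these papers gives an exponent $\beta$ above $1/5$. In the other direction, Behrend's construction~\cite{Be} from 1946 shows that $\beta\leq1/2$ whenever exactly one coefficient is negative. We prove that Behrend's exponent is the correct one in the limit of many variables.

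\begin{thm}\label{thm:intro}
For every $0<\eps<1/2$, there is $s_0=2^{O(1/\eps)}$ such that every invariant equation in at least $s_0$ variables satisfies
\[R(N)\leq e^{-(\log N)^{1/2-\eps}}N\]
for all sufficiently large $N$.
\end{thm}

For comparison, here is the construction for $x_1+\dots+x_{s-1}=(s-1)x_s$. Let $N=(sq)^k$ and
\[A=\Big\{1+\sum_{i=0}^{k-1}a_i(sq)^i : 0\leq a_i<q,\ \sum_i a_i^2=t\Big\},\]
with $t$ chosen so that $|A|\geq q^{k-2}/k$. There are no carries and spheres are strictly convex, so all solutions in $A$ are constant. Taking $q=2^k$ gives $|A|\geq e^{-O(\sqrt{\log N})}N$. Conlon and Lim~\cite{CL} showed that a bound of this shape is tight for sums of transcendental dilates, where the previous record also came from~\cite{Sa}, and drew attention to the parallel with Behrend's bound. Theorem~\ref{thm:intro} is a result of the same kind for Behrend's own problem, though with a loss of $\eps$ in the exponent.

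Better bounds in Bogolyubov's lemma, such as those in~\cite{Fe,HKL,PRS}, do not lead to the exponent $1/2$ by the usual route. There, a set of density $e^{-d}$ goes through about $d$ density increments, each of which raises the rank of a Bohr set and shrinks its radius. Even if each step added only $O(d)$ to the rank, the resulting exponent would be $1/3$. We instead prove an inverse theorem, Lemma~\ref{lem:inc}, in which the rank spent is nearly proportional to the logarithm of the density gained. This keeps the total rank close to $d$.

\section{Proof of Theorem~\ref{thm:intro}}

Only $O(N^{s-2})$ solutions in $[N]$ have a repeated coordinate, so Theorem~\ref{thm:intro} follows from the counting statement below. Ko\'sciuszko~\cite{Ko} proved such a statement for all $s\geq4$ with exponent $7$, and the construction above shows that the exponent cannot be less than $2$.

\begin{thm}\label{thm:count}
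Suppose that $1/\eps\geq100$ is an integer. For every invariant equation in $s\geq2^{1/\eps-1}$ variables, there is $C>0$ such that each $A\subseteq[N]$ with $|A|=\alpha N>0$ contains at least
\[\exp\big(-C\log^{2+40\eps}(2/\alpha)\big)N^{s-1}\]
solutions.
\end{thm}

From now on, $\eps$ is as in this theorem and $d$ is a large parameter, with $o(1)$ referring to $d\to\infty$. We work in a finite abelian group $G$, on which no constants depend. Measures are probability measures and $\mu_X$ is the law of $X$. Random variables are independent unless they are defined in terms of one another. We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy, with natural logarithms.

\subsection{Bohr norms and entropy}

A \emph{Bohr norm} $B=(\Gamma,M)$ consists of a set $\Gamma$ of characters and a real number $M\geq1$. We set
\[\|x\|_B=M\max_{\chi\in\Gamma}|1-\chi(x)|,\]
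which is $0$ if $\Gamma$ is empty. We say that $B'=(\Gamma',M')$ \emph{refines} $B$ if $\Gamma'\supseteq\Gamma$ and $M'\geq M$. It is an \emph{$(L,\delta)$-refinement} if also $|\Gamma'|\leq|\Gamma|+L\delta$ and $M'\leq e^LM$. We write $B'\succ B$ if $B'$ refines $B^+=(\Gamma,d^{100}M)$. The norms we use all have \emph{rank} $|\Gamma|\leq d^2$, and any statement that produces a refinement includes the hypothesis that the rank it allows is at most $d^2$.

A measure $\nu$ is \emph{$B$-smooth} if $\nu(x+t)\leq e^{\|t\|_B}\nu(x)$ for all $x$ and $t$. Such a measure is within $2\|t\|_B$ of its translate by $t$ in $\ell^1$. Smoothness is preserved by reflection, by averaging, by convolution with any measure and by refining $B$. The basic example is $\omega_B\propto e^{-\|x\|_B}$, and $U_B$ denotes a random variable with this law. Covering the circle by arcs shows that doubling the radius of a ball multiplies its size by at most $7^{|\Gamma|}$ and that the unit ball has density at least $(8M)^{-|\Gamma|}$. Hence,
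\begin{equation}\label{eq:bohr}
\EE e^{\|U_B\|_B/2}\leq7^{|\Gamma|}\qquad\text{and}\qquad\omega_B\leq e(8M)^{|\Gamma|}/|G|.
\end{equation}
In particular, $\EE\|U_{B'}\|_B\leq d^{-97}$ whenever $B'\succ B$, which we use without further comment.

We say that $X$ is \emph{$\delta$-dense for $B$} if $\mu_X\leq e^\delta\nu$ for some $B$-smooth $\nu$. We also set
\[D_B(X)=\min_{\nu\ B\text{-smooth}}D(X\|\nu)\qquad\text{and}\qquad\kappa(Z;X)=H(X+Z)-H(X)=I(Z;X+Z).\]
By data processing, $\kappa(Z;X+Y)\leq\kappa(Z;X)$. Moreover,
\begin{equation}\label{eq:kappa}
D_B(X)\leq\kappa(U_B;X)\qquad\text{and}\qquad\kappa(Z;X)\leq D_B(X)+\EE\|Z\|_B.
\end{equation}
The first inequality holds because $\kappa(U_B;X)$ is an average of the quantities $D(X\|X+U_B-u)$. The second holds because $H(X+Z)\leq-\EE\log\nu(X+Z)\leq-\EE\log\nu(X)+\EE\|Z\|_B$ for $B$-smooth $\nu$. We will also use the Gibbs variational inequality and its special case $F=-1_S\log\nu(S)$:
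\begin{equation}\label{eq:gibbs}
\EE F(X)\leq D(X\|\nu)+\log\EE_\nu e^F,\qquad\PP(X\in S)\log\frac1{\nu(S)}\leq D(X\|\nu)+1.
\end{equation}

Most of our work goes into the following result. It says that one addition reduces $\delta$ by any desired factor, at a cost polynomial in that factor. Write $L_r=r^{-16}d^\eps$.

\begin{thm}\label{thm:sum}
If $d$ is sufficiently large in terms of $\eps$, then the following holds for all $0<r\leq1$. Suppose that $\delta\geq r^{-2}d^\eps$, that $X$ and $Y$ are $\delta$-dense for $B$ and that $\PP(X+Y\in S)\geq1/2$. Then $\nu(S)\geq e^{-r\delta}$ for some measure $\nu$ which is smooth for an $(L_r,\delta)$-refinement of $B$.
\end{thm}

We need three preliminary lemmas. The first is Chang's argument~\cite{Ch}, localised as in~\cite{Sa}.

\begin{lem}\label{lem:chang}
Suppose that $D_B(T)\leq a$, where $a\geq1$, and $\kappa(T;Y)\leq\theta$. Then there is a refinement $B'$ of $B$, with at most $40a$ new characters and $M'\leq d^{O(1)}M$, and a $B'$-smooth measure $q$ with $\|\mu_Y-q\|_1=O(\sqrt\theta+d^{-90})$.
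\end{lem}

\begin{proof}
Let $\ell=\lceil40a\rceil$ and $\omega=\omega_{B^+}$, and consider the sets of characters
\[P=\{\xi:|\EE_\omega\xi|\geq1/3\}\qquad\text{and}\qquad\Sigma=\{\xi:|\EE\xi(T)|\geq1/2\}.\]
Comparing $\omega$ with its translates gives $|1-\xi(t)|\leq6\|t\|_{B^+}$ for $\xi\in P$. Choose a $B$-smooth $\nu$ with $D(T\|\nu)\leq a$ and note that $\nu'=\nu*\omega^{*\ell}\geq\nu/2$, by Jensen's inequality.

Call $\Theta\subseteq\Sigma$ dissociated if $P$ contains no product $\prod_{\xi\in\Theta}\xi^{n_\xi}$ with $n_\xi\in\{0,\pm1\}$ not all zero. Suppose that such a set has size $\ell$. Choose $|z_\xi|=1$ with $z_\xi\EE\xi(T)\geq1/2$ and let $F=\prod_{\xi\in\Theta}(1+\frac14\operatorname{Re}z_\xi\xi)$. Expanding gives $\EE_{\nu'}F\leq1+(5/4)^\ell3^{-\ell}\leq2$. Since $\log(1+y)\geq y-y^2$ for $|y|\leq1/4$, we also have $\EE\log F(T)\geq\ell/16$. Then~\eqref{eq:gibbs} gives $\ell/16\leq a+2\log2$, which is false.

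A maximal dissociated $\Theta$ therefore has size at most $40a$, and each $\xi\in\Sigma$ is an element of $P$ times a product of the above form, possibly empty. Setting $B_1=(\Gamma\cup\Theta,d^{200}M)$, we get $\EE|1-\xi(U_{B_1})|\leq d^{-90}$ for all $\xi\in\Sigma$.

Let $\psi=\sqrt{\mu_Y}$. As relative entropy dominates the squared $\ell^2$ distance between square roots,
\[\theta\geq\EE\big\|\psi(\cdot-T)-\sqrt{\mu_{Y+T}}\big\|_2^2\geq1-\|\psi*\mu_T\|_2^2.\]
By Parseval's identity, at most $4\theta/3$ of the Fourier mass of $\psi$ lies outside $\Sigma$. It follows that $\|\psi-\psi*\omega_{B_1}\|_2=O(\sqrt\theta+d^{-90})$. We may thus take $q\propto(\psi*\omega_{B_1})^2$ and $B'=(\Gamma\cup\Theta,2d^{200}M)$.
\end{proof}

The second is a form of the pinning lemma of Montanari~\cite{Mo} and Raghavendra and Tan~\cite{RT}. It plays the part usually taken by Croot--Sisask sampling~\cite{CS}.

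\begin{lem}\label{lem:pin}
Suppose that $D_B(X)\leq a$ and $D_B(Y)\leq b$, where $a,b\geq1$. For any real $k\geq1$, there is a random variable $T$, independent of $X$ and $Y$, with
\[D_{B^+}(T)\leq8ka,\qquad I(X+T;Y-T)\leq8b/k\qquad\text{and}\qquad\EE\|T\|_B\leq d^{-96}.\]
\end{lem}

\begin{proof}
Let $V=U_{B^+}$ and $W_j=(V+X_1,\dots,V+X_j)$, where the $X_i$ are copies of $X$. By the chain rule and~\eqref{eq:kappa},
\[\sum_{0\leq j<k}I(V+X_{j+1};Y-V\mid W_j)\leq I(V;Y-V)\leq2b,\]
so some term is at most $2b/k$. For this $j$, we have $I(V;W_j)\leq j\kappa(V;X)\leq2ka$. By Markov's inequality, we may take $T$ to be $V$ conditioned on a suitable value of $W_j$.
\end{proof}

The third is a crude almost-periodicity result, which we will apply only when $\delta$ is very small compared to $d$.

\begin{lem}\label{lem:finish}
Suppose that $X$ and $Y$ are $\delta$-dense for $B$, where $2\leq\delta\leq d$. Then there is a refinement $B'$ of $B$, with $O(\delta^6)$ new characters and $M'\leq d^{O(1)}M$, and a $B'$-smooth measure $q$ with $\|\mu_{X+Y}-q\|_1=O(\delta^{-1/2})$.
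\end{lem}

\begin{proof}
Take $T$ from Lemma~\ref{lem:pin} with $k=\delta^5$ and let $T'$ be a copy of it. Set $Z=X+Y$ and $Z'=Z+T-T'$. Then $D(Z\|Z')\leq I(X+T;Y-T)$, so $\|\mu_Z-\mu_{Z'}\|_1=O(\delta^{-2})$ by Pinsker's inequality. Choose a $B$-smooth $\nu$ with $\mu_Z\leq e^\delta\nu$ and let $\pi=(1-1/\delta)\mu_Z+\nu/\delta$. Since $|\log(\pi/\nu)|\leq\delta$,
\[H(Z')\leq-\EE\log\pi(Z')\leq-\EE\log\pi(Z)+2\EE\|T\|_B+\delta\|\mu_Z-\mu_{Z'}\|_1\leq H(Z)+O(1/\delta).\]
Hence, $\kappa(T;Z)=O(1/\delta)$ and Lemma~\ref{lem:chang} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sum} for fixed $r$}

This case is related to the moderate-doubling theorem of Cohen and Zakharov~\cite{CZ} in $\mathbb{F}_2^n$. We begin with a Freiman-type statement relative to a Bohr norm. Its proof is a dual form of Raghavan's minimisation argument~\cite{Ra}, which builds on the work of Gowers, Green, Manners and Tao~\cite{GGMT}.

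\begin{lem}\label{lem:freiman}
Suppose that $X$ is $a$-dense for $B$, where $1\leq a\leq d^2$. Let $X'$ be a copy of $X$, let $U=U_B$ and set
\[\Delta=H(X+U,X'+U)-H(X+U)-H(X).\]
Then there is $B'\succ B$, with $O(d^{\eps/5}a)$ new characters and $M'\leq d^{O(1)}M$, such that
\[\kappa(U_{B'};X)\leq200\Delta/\eps+3.\]
\end{lem}

\begin{proof}
Let $\eta=\eps/100$ and define
\[\Delta(Y_1,Y_2)=H(Y_1+U,Y_2+U)-\tfrac12\sum_{i=1}^2\big(H(Y_i+U)+H(Y_i)\big)\geq0.\]
Given also $Z_1$ and $Z_2$, write
\[K=\kappa(Z_1;Y_1)+\kappa(Z_2;Y_2)\qquad\text{and}\qquad F=I(Z_1;Y_1+Z_1,Y_2+Z_1\mid Z_1-Z_2).\]
Replacing each $Y_i$ by $Y_i+Z_i$ increases the first term of $\Delta(Y_1,Y_2)$ by
\[I(Z_1-Z_2;\bA)+I(Z_1;\bA\mid Z_1-Z_2),\qquad\text{where }\bA=(Y_1+Z_1+U,Y_2+Z_2+U).\]
The first summand is at most $I(Z_1-Z_2;Y_1+Z_1,Y_2+Z_2)=K-F$. The second is at most $I(Z_1;Z_1+U\mid Z_1-Z_2)\leq\EE\|Z_1\|_B$. Thus, $\Delta(Y_1,Y_2)$ increases by at most $K/2-F+\EE\|Z_1\|_B$, while $H(Y_1)+H(Y_2)$ increases by $K$.

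Start from $(X,X')$ and make this replacement whenever some $Z_1,Z_2$ violate
\begin{equation}\label{eq:stable}
F\leq\tfrac{1+\eta}2K+\EE\|Z_1\|_B+d^{-20}.
\end{equation}
Each step lowers $\Delta(Y_1,Y_2)$ by at least $\eta K/2+d^{-20}$. We therefore reach a pair for which~\eqref{eq:stable} always holds and $H(Y_1)\leq H(X)+2\Delta/\eta$. Each $Y_i$ is a copy of $X$ plus an independent variable, so it is $a$-dense for $B$.

Let $V=U_{B^+}$. A \emph{round} consists of the three observations $V+Y_0$, $V+Y_1$ and $V+Y_2$, where $Y_0$ is a copy of $V$ and fresh copies of the $Y_i$ are used each time. Let $W_n$ consist of $n$ rounds and set
\[b_n=I(V;V+Y_1\mid W_n)+I(V;V+Y_2\mid W_n).\]
Conditioning on further observations can only decrease these terms, and $b_0\leq3a$. Let $(V',W_n')$ be a copy of $(V,W_n)$. Apply~\eqref{eq:stable} to $V$ and $V'$, conditioned on values of $W_n$ and $W_n'$, and average. The average of $K$ is $b_n$. The triple $(W_n,W_n',V-V')$ is equivalent to $2n$ rounds and the first observation of one more, so the chain rule shows that the average of $F$ is at least $b_{2n+1}$. Hence, $b_{2n+1}\leq\frac{1+\eta}2b_n+2d^{-20}$, which gives
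\[b_{2^j-1}\leq3a\big(\tfrac{1+\eta}2\big)^j+5d^{-20}.\]
Taking $n=2^j-1$ with $d^{10}\leq2^j<2d^{10}$, we find that $b_n\leq d^{-7}$ and $\sum_{i<n}b_i\leq d^{20\eta}a$.

The law of $V$ given only the first observation from each of the $n$ rounds is proportional to a product of $n+1$ translates of $\omega_{B^+}$, so it is $B^{++}$-smooth. By the chain rule, the relative entropy of $V$ given $W_n$ with respect to this law is, on average, at most $\sum_{i<n}b_i$. Conditioning $V$ on a suitable value of $W_n$ thus gives $T$ with $D_{B^{++}}(T)\leq3d^{20\eta}a$ and $\kappa(T;Y_1)\leq3d^{-7}$.

Lemma~\ref{lem:chang} now provides a refinement $B_1$ and a $B_1$-smooth $q$ with $\|\mu_{Y_1}-q\|_1=O(d^{-3})$. Choose a $B$-smooth $\nu$ with $\mu_{Y_1}\leq e^a\nu$. Splitting according to whether $\mu_{Y_1}\leq2q$, we obtain
\[D_{B_1}(Y_1)\leq D\big(Y_1\,\big\|\,\tfrac12(q+\nu)\big)\leq\log4+(a+1)\|\mu_{Y_1}-q\|_1\leq2.\]
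For $B'=B_1^+$, it follows that $H(X+U_{B'})\leq H(Y_1+U_{B'})\leq H(Y_1)+3\leq H(X)+2\Delta/\eta+3$.
\end{proof}

The next lemma is purely combinatorial. Let $h$ be a real-valued function on the finitely generated subgroups of the free abelian group on $e_1,e_2,\dots$. We write $h(\Lambda,\Lambda')$ for its value on the subgroup generated by $\Lambda$ and $\Lambda'$, allow vectors as arguments and set $h(\Lambda\mid\Lambda')=h(\Lambda,\Lambda')-h(\Lambda')$. Given $C\geq1$, we call $h$ \emph{$C$-good} if:
\begin{enumerate}
\item[(i)] $h(0)=0$, and $h(\Lambda\mid\Lambda')$ is non-negative and does not increase when $\Lambda'$ is enlarged;
\item[(ii)] $h$ is invariant under permuting coordinates and additive on subgroups with disjoint supports;
\item[(iii)] whenever $\Lambda,u,v$ are supported on one set of coordinates and $\Lambda',w$ on a disjoint set, the function $\bar h=h(\cdot\mid\Lambda,\Lambda')$ satisfies
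\[\bar h(w\mid u+v+w)\leq C\big(2\bar h(u)+2\bar h(v)+2\bar h(u+v)-3\bar h(u,v)\big).\]
\end{enumerate}
The proof below uses sums, fibres and conditionally independent partial sums in the manner of~\cite{GGMT}, but needs no assumption on torsion.

\begin{lem}\label{lem:cube}
Every $C$-good function satisfies $h(e_1+e_2)=2h(e_1)$.
\end{lem}

\begin{proof}
Call $x_1,\dots,x_k$ independent if $h(x_1,\dots,x_k)=\sum_ih(x_i)$. For any function satisfying (i) and any independent $x,y,w$, we have $h(x+y)\geq h(x+y\mid y)=h(x)$ and
\begin{equation}\label{eq:kv}
h(w+x+y)-h(w+x)=h(y)-h(y\mid w+x+y)\leq h(y)-h(y\mid w+y,x)=h(w+y)-h(w).
\end{equation}

The $C$-good functions with $h(e_1)=1$ form a compact set under pointwise convergence. Suppose that the minimum $\rho$ of $h(e_1+e_2)$ over this set is less than $2$ and let $h$ be a minimiser. Note that $\rho\geq1$. Define $h^+$ by substituting $e_{2i-1}+e_{2i}$ for each $e_i$. Define $h^-$ by substituting $e_{2i-1}$ for each $e_i$ and conditioning on $e_{2i-1}+e_{2i}$ for all $i$ in a finite set containing the support; by (ii), the choice of this set does not matter. Both functions are $C$-good, with $h^+(e_1)=\rho$ and $h^-(e_1)=2-\rho$. Therefore,
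\begin{align*}
2\rho=h(e_1+e_3,e_2+e_4)&=h(e_1+\dots+e_4)+h(e_1+e_3\mid e_1+\dots+e_4)\\
&\geq h^+(e_1+e_2)+h^-(e_1+e_2)\geq\rho^2+\rho(2-\rho)=2\rho.
\end{align*}
So $h^+/\rho$ and $h^-/(2-\rho)$ are again minimisers. By induction, every minimiser takes the value $\rho^t$ on a sum of $2^t$ distinct basis vectors.

Let $t=2^j$ and index $2^t$ of the basis vectors by $x\in\{0,1\}^t$. Set $\sigma=\sum_xe_x$, $u_i=\sum_{x:x_i=1}e_x$ and $\bar h=h(\cdot\mid\sigma)$. Then $\bar h(u_i)=(2-\rho)\rho^{t-1}$. Let $\Lambda_i$ be generated by the vectors $e_x+e_{x'}$ with $x$ and $x'$ differing exactly in the $i$th place. This group contains $\sigma$ and every $u_k$ with $k\neq i$. Since $h(u_i\mid\Lambda_i)$ is the value of $h^-$ on a sum of $2^{t-1}$ basis vectors, it also equals $(2-\rho)\rho^{t-1}$. Hence, $u_1,\dots,u_t$ are independent for $\bar h$.

Let $b_i=\bar h(u_1+\dots+u_{2^i})$. Writing its coefficients in binary, we see that $u_1+\dots+u_t$ lies in a group generated by $j+1$ vectors with entries in $\{0,1\}$ and support in the cube. Thus, $b_j\leq(j+1)\rho^t$, so $b_j/b_0=O(j)$.

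Now let $w$ be a sum of $n$ new basis vectors, with $n$ a power of $2$. By~\eqref{eq:kv}, adding one more basis vector to $w$ increases $h(w)$ by at most $h(w)/n$, which tends to $0$ as $n\to\infty$ because $\rho<2$. For $i<j$, let $u$ be the sum of the first $2^i$ of the $u_k$ and $v$ the sum of the next $2^i$. Applying~\eqref{eq:kv} first to $\bar h$ and then to $h$,
\[\bar h(u+v+w)-\bar h(w)\leq t\big(h(u_1+w)-h(w)\big)\leq t2^th(w)/n\to0.\]
It follows that $\bar h(w\mid u+v+w)\to b_{i+1}$, so (iii) gives $b_{i+1}\leq2C(b_{i+1}-b_i)$. But then $b_j/b_0\geq(1+\frac1{2C})^j$, which is impossible for large $j$.
\end{proof}

We combine the last two lemmas by a compactness argument.

\begin{lem}\label{lem:base}
Let $r>0$ and let $d$ be sufficiently large in terms of $r$ and $\eps$. If $\delta\geq d^\eps$ and $X_1,X_2$ are copies of a variable which is $\delta$-dense for $B$, then $D_{B'}(X_1-X_2)\leq r\delta$ for some $(d^\eps,\delta)$-refinement $B'$ of $B$.
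\end{lem}

\begin{proof}
Suppose that there is a sequence of counterexamples with $d\to\infty$. All groups, norms and random variables below are indexed by this sequence, while integer vectors are fixed. Write $\ang Q$ for the limit of $Q/\delta$ along a non-principal ultrafilter. Call $B'$ \emph{admissible} if it is an $(O(d^{\eps/2}),\delta)$-refinement of $B$. The admissible norms are directed by $\succ$.

For a finite list $\Lambda$ in $\ZZ^n$, let $U_{B'}\Lambda=\sum_{v\in\Lambda}U_vv\in G^n$, where the $U_v$ are copies of $U_{B'}$. For a random vector $\bY\in G^n$, define
\[h_\bY(\Lambda)=\inf_{B'\text{ admissible}}\ang{\kappa(U_{B'}\Lambda;\bY)}.\]
If $B''\succ B'$ and $\Lambda'$ lies in the group generated by $\Lambda$, then
\begin{equation}\label{eq:absorb}
H(\bY+U_{B''}\Lambda')\leq H(\bY+U_{B'}\Lambda+U_{B''}\Lambda')\leq H(\bY+U_{B'}\Lambda)+o(1).
\end{equation}
Indeed, $U_{B''}\Lambda'=\sum_{v\in\Lambda}Z_vv$ with $\EE\|Z_v\|_{B'}=o(1)$, and adding it raises the entropy by at most $\sum_v\kappa(Z_v;U_v)=o(1)$. So $h_\bY(\Lambda)$ depends only on the group generated by $\Lambda$, and the infimum is approached by all sufficiently fine admissible norms. Where it is finite, $h_\bY$ satisfies (i), by data processing. For the same reason,
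\begin{equation}\label{eq:project}
h_\bY(\Lambda\mid\Lambda')\geq h_{\pi\bY}(\pi\Lambda\mid\pi\Lambda')
\end{equation}
for any integer matrix $\pi$. Call $\bY$ \emph{tame} if $\mu_\bY\leq e^{O(\delta)}\nu$ for a measure $\nu$ which is $B$-smooth in each coordinate. In this case, $h_\bY$ is finite, by the proof of~\eqref{eq:kappa}.

Let $h$ be the function obtained from a sequence $X_1,X_2,\dots$ of copies of our variable. It satisfies (i) and (ii) and, by~\eqref{eq:project} and~\eqref{eq:kappa},
\[2h(e_1)-h(e_1+e_2)=h(e_1\mid e_1+e_2)\geq h_{X_1-X_2}(1)\geq r.\]
We will contradict Lemma~\ref{lem:cube} by verifying (iii) with $C=200/\eps$.

Given $\Lambda,\Lambda',u,v,w$ as in (iii), form $\bY$ by adding $U_{B'}\Lambda$ to the first block of the $X_i$ and $\bZ$ by adding $U_{B'}\Lambda'$ to the second. These vectors are independent and tame. By~\eqref{eq:absorb}, $h_{(\bY,\bZ)}$ tends to $h(\cdot\mid\Lambda,\Lambda')$ as $B'$ becomes finer. We may therefore assume that $\bar h=h_{(\bY,\bZ)}$. Write
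\[z=u+v\qquad\text{and}\qquad E=2\bar h(u)+2\bar h(v)+2\bar h(z)-3\bar h(u,v).\]

The next step is a version of the entropic Balog--Szemer\'edi--Gowers argument~\cite{Ta}. Fix $\theta>0$. Let $T=U_{B_1}$ and $\bO=\bY-Tz$, where $B_1\succ B$ is admissible and fine enough that $\ang{I(T;\bO)}\leq\bar h(z)+\theta$. Let $(\bY',T')$ be a copy of $(\bY,T)$, conditionally independent of it given $\bO$, so that $\bY'=\bO+T'z$. Write $g=h_{(\bY,\bY')}$ and let $\Omega$ be generated by
\[f=(z,0),\quad f'=(0,z),\quad\bar u=(u,u),\quad\bar v=(v,v),\]
noting that $f+f'=\bar u+\bar v$. The pair $(\bY,\bY')$ is a linear image of $(\bY,T,T')$, under which $(u,0,0)$, $(v,0,0)$ and $(0,0,1)$ map to generators of $\Omega$. We have
\[H(\bY,T,T')=H(\bY)+H(T)+H(T')-I(T;\bO),\]
and adding $U_{B''}$ to $T'$ changes $H(T')$ by $o(1)$ if $B''\succ B_1$. Subadditivity of entropy and~\eqref{eq:project} thus give
\[g(\Omega)\leq\bar h(u,v)+\bar h(z)+\theta.\]
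Projecting to $\bY$ and to $\bY'$, we also have
\[g(\Omega)=g(\bar v)+g(f\mid\bar v)+g(f'\mid f,\bar v)\geq g(\bar v)+2\bar h(z\mid v),\]
and likewise with $u$ in place of $v$. Hence,
\begin{equation}\label{eq:bsg}
g(f\mid f+f')\geq g(\Omega)-g(\bar u)-g(\bar v)\geq2\bar h(z\mid u)+2\bar h(z\mid v)-g(\Omega)\geq\bar h(z)-E-\theta.
\end{equation}

Choose an admissible $B_2\succ B_1$ at which $g(f\mid f+f')$, $\bar h(w\mid z+w)$ and $\bar h(w)$ are all attained to within $\theta$, and let $U,U'$ be copies of $U_{B_2}$. Let $T_y$ be $T$ conditioned on $\bO=y$ and let $\Delta(y)\geq0$ be the quantity in Lemma~\ref{lem:freiman} for $T_y$ and $B_2$. By subadditivity,
\[\EE\Delta(\bO)+I(U';T+U+U',T'+U\mid\bO)\leq H(T+U+U')-H(T\mid\bO)\leq I(T;\bO)+o(1).\]
The mutual information on the left is at least $I(U';(\bY,\bY')+U'f+U(f+f'))$, so~\eqref{eq:bsg} gives $\ang{\EE\Delta(\bO)}\leq E+3\theta$. Next, let
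\[\bA_y=(T_y+U,\bZ+Uw)\qquad\text{and}\qquad\phi(y)=\kappa\big((0,U'w);\bA_y\big).\]
Then $\EE\phi(\bO)\geq I(U';\bY+Uz,\bZ+Uw+U'w)$, so that
\begin{equation}\label{eq:average}
\ang{\EE\big(\phi(\bO)-C\Delta(\bO)\big)}\geq\bar h(w\mid z+w)-\theta-C(E+3\theta).
\end{equation}

It remains to show that the left-hand side is at most $\theta$. Take $\nu$ witnessing the tameness of $\bY$. Then
\[\mu_{T_y}(t)\leq e^{O(\delta)}\omega_{B_1}(t)\nu(y+tz)/\mu_\bO(y)\]
and $\sum_{y,t}\omega_{B_1}(t)\nu(y+tz)=1$. By Markov's inequality, $T_y$ is $O(\delta)$-dense for $B_2$ outside a set of $y$ of probability at most $e^{-\delta}$. Since $\phi(y)\leq\kappa(U'w;\bZ)=O(\delta)$, the exceptional $y$ contribute at most $o(1)$ to the expectation in~\eqref{eq:average}. Among the others, choose $y$ maximising $\phi(y)-C\Delta(y)$. Lemma~\ref{lem:freiman} gives an admissible $B_3\succ B_2$ such that $U''=U_{B_3}$ satisfies $\kappa(U'';T_y)\leq C\Delta(y)+3$. Now
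\[\phi(y)\leq\kappa\big((0,U''w);\bA_y\big)+\kappa\big((0,U'w);\bA_y+(0,U''w)\big).\]
The first term is at most $I(U'';T_y-U'',U+U'')\leq\kappa(U'';T_y)+o(1)$. The second is at most
\[\kappa(U'w;\bZ+U''w)\leq\kappa(U'w;\bZ)-\kappa(U''w;\bZ)+o(1),\]
by~\eqref{eq:absorb}. By the choice of $B_2$, we conclude that $\ang{\phi(y)-C\Delta(y)}\leq\theta$. Letting $\theta\to0$ in~\eqref{eq:average} proves (iii).
\end{proof}

This proves Theorem~\ref{thm:sum} for all $r$ above any fixed positive constant. Indeed, let $X_1$ and $X_2$ have law $\frac12(\mu_X+\mu_{-Y})$. They are $\delta$-dense for $B$ and $\PP(X_1-X_2\in S)\geq1/8$. By~\eqref{eq:gibbs}, some $B'$-smooth $\nu$ has $\log(1/\nu(S))\leq8(D_{B'}(X_1-X_2)+1)$, and Lemma~\ref{lem:base} makes this an arbitrarily small multiple of $\delta$.

\subsection{Proof of Theorem~\ref{thm:sum} for small $r$}

To obtain polynomial dependence on $r$, we show that the theorem improves itself. We first turn it into an inverse theorem, by dependent random choice of the kind used in~\cite{KM}.

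\begin{lem}\label{lem:inc}
Assume that Theorem~\ref{thm:sum} holds for $r$ and let $\delta\geq r^{-2}d^\eps$ and $\gamma\geq r\delta$. For $i=1,2$, let $\nu_i$ be $B$-smooth and let $f_i:G\to[0,e^\delta]$ satisfy $\EE_{\nu_i}f_i\leq1$. Suppose that
\[\big((f_1\nu_1)*(f_2\nu_2)\big)(S)\geq e^{-\gamma}\qquad\text{and}\qquad(\nu_1*\nu_2)(S)\leq e^{-20\gamma}.\]
Then $\EE_\nu f_i\geq e^{6\gamma}$ for some $i$ and some $\nu$ which is smooth for a $(3L_r,\delta)$-refinement of $B$.
\end{lem}

\begin{proof}
Choose $x$ and $y$ at random according to $\nu_1$ and $\nu_2$. With $\omega=\omega_{B^+}$, set
\[\psi(u)=f_1(x+u)f_2(y-u)1_{\|u\|_B\leq1}\qquad\text{and}\qquad m=\EE_\omega\psi.\]
By smoothness, $\EE[m1_S(x+y)]\geq e^{-\gamma-3}$, so the Cauchy--Schwarz inequality gives $\EE m^2\geq K$, where $K=e^{18\gamma-6}$. Let $g_i(t)=\sum_z\nu_i(z)f_i(z)f_i(z+t)$. Smoothness also gives
\[\EE_{x,y}\psi(u)\psi(u')\leq e^2g_1(u-u')g_2(u-u').\]
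Let $S'=\{t:e^2g_1(t)g_2(t)\geq K/4\}$ and let $b$ be the average of $\psi(u)\psi(u')1_{u-u'\notin S'}$ with respect to $\omega\times\omega$. Then $\EE(m^2-2b)\geq K/2\geq1$, so we may fix $x$ and $y$ with $m\geq1$ and $b\leq m^2/2$.

If $T$ and $T'$ have law $\psi\omega/m$, then they are $2\delta$-dense for $B^+$ and $\PP(T-T'\in S')\geq1/2$. Theorem~\ref{thm:sum} gives a measure $\nu$, smooth for a $(3L_r,\delta)$-refinement of $B$, with $\nu(S')\geq e^{-2\gamma}$. Since $g_1+g_2\geq\sqrt K/e$ on $S'$, we have $\EE_\nu g_i\geq e^{7\gamma-5}\geq e^{6\gamma}$ for some $i$. As $\EE_{\nu_i}f_i\leq1$, some translate of $\nu$ has the required property.
\end{proof}

Iterating this lemma lets us merge two summands into a much denser one, even when the event of interest is rare.

\begin{lem}\label{lem:merge}
Assume that Theorem~\ref{thm:sum} holds for some $r\leq1/6$ and let $\delta\geq r^{-2}d^\eps$. Suppose that $X_1$ and $X_2$ are $\delta$-dense for $B$ and that $p=\PP(X_1+X_2+Z\in S)\geq2e^{-r\delta}$. Then $\PP(X+Z\in S)\geq p/2$ for some $X$ which is $40r\delta$-dense for an $(L_r/r,\delta)$-refinement of $B$.
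\end{lem}

\begin{proof}
Let $S'=\{x:\PP(x+Z\in S)\geq p/2\}$, so that $\PP(X_1+X_2\in S')\geq e^{-r\delta}$. Set $\gamma=2r\delta$. We will modify $X_1$, $X_2$ and the norm in steps. At each stage, $\mu_{X_i}\leq e^{\delta_i}\nu_i$ for measures $\nu_i$ which are smooth for the current norm, starting with $\delta_1=\delta_2=\delta$. If $(\nu_1*\nu_2)(S')\geq e^{-20\gamma}$, we stop and let $X$ have the law $\nu_1*\nu_2$ conditioned on $S'$.

Otherwise, let $p'=\PP(X_1+X_2\in S')$ and set
\[A_i=\{x:\PP(x+X_{3-i}\in S')\geq p'/4\}\qquad\text{and}\qquad f_i=1_{A_i}\mu_{X_i}/\nu_i.\]
Then $(f_1\nu_1)*(f_2\nu_2)$ gives $S'$ mass at least $p'/2$. Provided that $p'\geq2e^{-\gamma}$, Lemma~\ref{lem:inc} supplies $i$ and $\nu$ with $\EE_\nu f_i\geq e^{6\gamma}$. We replace $X_i$ by a variable with law proportional to $f_i\nu$. This lowers $\delta_i$ by $6\gamma$ and divides $p'$ by at most $4$. As the $\delta_i$ are non-negative, there are at most $1/(6r)$ steps. Finally, $4^{-1/(6r)}e^{-r\delta}\geq2e^{-\gamma}$, so the proviso holds throughout.
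\end{proof}

The key observation is that Lemma~\ref{lem:pin} works in the opposite direction, splitting two summands into four sparser ones. Splitting twice and then merging in the right order gains more than a single merge would.

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Since we know the theorem for $r$ above any fixed constant, it suffices to deduce it for $r^{5/4}$ from its truth for $r$, whenever $r$ is below a suitable absolute constant. So let $\delta\geq r^{-5/2}d^\eps$, let $X$, $Y$ and $S$ be as in the statement and set $k=(40r)^{-4/3}$.

Lemma~\ref{lem:pin} gives $T$ with $D_{B^+}(T)\leq8k\delta$ and $I(X+T;Y-T)\leq8\delta/k$. Sample a pair from $\mu_X\times\mu_T$, conditioned to have sum $X+T$, and a pair from $\mu_Y\times\mu_{-T}$, conditioned to have sum $Y-T$. These four variables add up to $X+Y$. Each pair has exactly its product law and the mutual information between the pairs is at most $8\delta/k$.

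Now split each pair in the same way, with fresh randomness, using Lemma~\ref{lem:pin} with $a=\delta$, $b=8k\delta$ and $k^2$ in place of $k$. We obtain eight variables with sum $X+Y$. The value of $D_{B^{++}}$ is at most $\delta$ for two of them, at most $8k\delta$ for two more and at most $8k^2\delta$ for the other four. The relative entropy of their joint law with respect to the product of their laws is at most $(8+64+64)\delta/k$.

If $D(Z\|\nu)\leq a$ with $a\geq1$, then~\eqref{eq:gibbs} shows that $Z$ lies in the set where $\mu_Z\leq e^{100a}\nu$ with probability at least $49/50$. Hence, with probability at least $1/3$, all eight variables lie in the corresponding sets and their sum lies in $S$. By~\eqref{eq:gibbs} and $\delta\geq k$, this event has probability at least $e^{-411\delta/k}$ under the product law. Conditioning each variable on its set, we get eight independent variables whose sum lies in $S$ with at least this probability. With $K=10^5$, two are $K\delta$-dense, two are $Kk\delta$-dense and four are $Kk^2\delta$-dense for $B^{++}$.

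Let $\delta_j=Kk^{2-3j/4}\delta$, so that $\delta_{j+1}=40r\delta_j$. We apply Lemma~\ref{lem:merge} seven times, each time refining the current norm:
\begin{itemize}
\item merge the four $\delta_0$-dense variables into two $\delta_1$-dense ones;
\item since $Kk\delta\leq\delta_1$, there are now four $\delta_1$-dense variables, which we merge into two $\delta_2$-dense ones;
\item since $K\delta\leq\delta_2$, there are now four $\delta_2$-dense variables, which we merge into two $\delta_3$-dense ones;
\item merge these into a single $\delta_4$-dense variable.
\end{itemize}
The hypotheses hold because $\delta_3\geq r^{-2}d^\eps$ and $2^{-7}e^{-411\delta/k}\geq e^{-2500\delta/k}=e^{-r\delta_3}$. The last variable lies in $S$ with probability at least $e^{-\delta_4}$, so some measure $\nu$, smooth for the final norm, has $\nu(S)\geq e^{-2\delta_4}$. For small $r$, we have $2\delta_4=2K\delta/k\leq r^{5/4}\delta$. The final norm is an $(8Kk^2L_r/r,\delta)$-refinement of $B$ and, again for small $r$, we have $8Kk^2L_r/r\leq r^{-4}L_r=L_{r^{5/4}}$.
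\end{proof}

\subsection{Counting solutions}

With Lemma~\ref{lem:inc} available for all $r$, a single extremal choice of Bohr norm gives the count.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Implied constants may now depend on the equation. View $A$ as a subset of $G=\ZZ/p\ZZ$, where $p=O(N)$ is a prime larger than $N\sum_i|c_i|$, so that no new solutions arise. Choose a sufficiently large $d=O(\log(2/\alpha))$ with $|A|\geq2e^{-d}p$. Set
\[\lambda=d^{-20\eps},\qquad J=1/\eps-3,\qquad m=2^{J+1},\]
so that $s\geq2m$. Write $\cx(B)=|\Gamma|+\log M$. Among all Bohr norms $B$, of any rank, and all $B$-smooth $\nu$, choose a pair maximising $\log\nu(A)-\lambda\cx(B)$. Let $\beta=\nu(A)$. Comparison with the uniform measure shows that $\beta\geq2e^{-d}$ and $\cx(B)\leq d/\lambda$, so all ranks below are $o(d^2)$. Invertible affine maps take smooth measures to measures which are smooth for a norm of the same complexity. Hence,
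\begin{equation}\label{eq:max}
\nu'\big(c_i\cdot(A-x)\big)\leq\beta e^{\lambda(\cx(B')-\cx(B))}
\end{equation}
for all $i$, all $x\in G$, all $B'$ and all $B'$-smooth $\nu'$.

Define $B_0$ by $\|x\|_{B_0}=\|x/(c_1\cdots c_s)\|_B$ and let $B_1=B_0^+$ and $\omega=\omega_{B_1}$. Let $U_i$ have law $\omega$ for $i\leq2m$ and $\omega_{B_1^+}$ for $i>2m$. Set $\beta_i(x)=\PP(x+U_i/c_i\in A)$. Since $\EE\|U_i/c_i\|_B=o(1)$, we have $\EE_\nu\beta_i\geq(1-o(1))\beta$, while~\eqref{eq:max} gives $\beta_i\leq(1+o(1))\beta$ everywhere. We may therefore fix $x$ with $\beta_i(x)=(1+o(1))\beta$ for every $i$. Let $X_i$ be $U_i$ conditioned to lie in $A_i=c_i\cdot(A-x)$.

For non-empty $Q\subseteq[2m]$, write $X_Q=\sum_{i\in Q}X_i$, $\nu_Q=\omega^{*|Q|}$ and $F_Q=\mu_{X_Q}/\nu_Q$. We claim that
\begin{equation}\label{eq:spread}
\log\EE_{\nu'}F_Q\leq2m\lambda\big(\cx(B')-\cx(B)\big)+o(1)
\end{equation}
whenever $B'=(\Gamma',M')$ refines $B_1$ and $\nu'$ is $B'$-smooth. Indeed, $\EE_{\nu'}F_Q=\pi(\prod_{i\in Q}A_i)/\prod_{i\in Q}\beta_i(x)$, where $\pi$ is the measure on $G^Q$ given by
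\[\pi\big((y_i)_{i\in Q}\big)=\frac{\nu'(\sum_iy_i)}{\nu_Q(\sum_iy_i)}\prod_i\omega(y_i).\]
This is $(\Gamma',3M')$-smooth in each coordinate, so the law of each coordinate given the earlier ones is also $(\Gamma',3M')$-smooth. The claim follows by applying~\eqref{eq:max} to each coordinate in turn.

Let $\delta_j=d^{1-j\eps}$. We show by induction on $j\leq J$ that
\begin{equation}\label{eq:flat}
\PP\big(F_Q(X_Q)>e^{\delta_j}\big)=o(1)\qquad\text{whenever }|Q|=2^j.
\end{equation}
For $j=0$, we have $F_Q\leq e^d$ everywhere. Suppose that~\eqref{eq:flat} holds for some $j<J$ and split a set $Q$ of size $2^{j+1}$ into halves $Q_1$ and $Q_2$. Let $r=d^{-\eps}/20$ and $\gamma=r\delta_j$, noting that $\delta_j\geq d^{4\eps}\geq r^{-2}d^\eps$. Let $f_i$ equal $F_{Q_i}$ where this is at most $e^{\delta_j}$ and $0$ elsewhere. By Markov's inequality, the set $S=\{F_Q>e^{\delta_{j+1}}\}$ has $\nu_Q(S)\leq e^{-20\gamma}$. If $(f_1\nu_{Q_1})*(f_2\nu_{Q_2})$ gave $S$ mass at least $e^{-\gamma}$, then Lemma~\ref{lem:inc} and~\eqref{eq:spread} would yield
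\[6\gamma=O(\lambda L_r\delta_j)=O(d^{-3\eps}\delta_j),\]
which is false for large $d$. Thus, $\PP(X_Q\in S)\leq e^{-\gamma}+o(1)$, completing the induction.

Now suppose that $|Q|=m$. By~\eqref{eq:flat}, the sum over each half of $Q$ is within $o(1)$ in total variation of a variable which is $(d^{3\eps}+1)$-dense for $B_1$. By Lemma~\ref{lem:finish}, $\mu_{X_Q}$ is within $o(1)$ of a $B'$-smooth measure, where $B'$ refines $B_1$ and $\cx(B')-\cx(B)=O(d^{18\eps})$. Convolution with $\omega'=\omega_{(B')^+}$ therefore changes both $\mu_{X_Q}$ and $\nu_Q$ by $o(1)$ in $\ell^1$. For each $y$, applying~\eqref{eq:spread} to the $(B')^{++}$-smooth measure proportional to $\nu_Q(\cdot)\,\omega'(y-\cdot)$ gives
\[(\mu_{X_Q}*\omega')(y)\leq e^{o(1)}(\nu_Q*\omega')(y).\]
Both convolutions have total mass $1$, so it follows that $\|\mu_{X_Q}-\omega^{*m}\|_1=o(1)$.

For $i>2m$, \eqref{eq:bohr} and~\eqref{eq:gibbs} give $\EE\|X_i\|_{B_1^+}=O(d^2)$, so $\EE\|X_i\|_{B_1}=o(1)$. As $\omega^{*m}$ is symmetric and $B_1$-smooth, the laws $\mu$ of $X_1+\dots+X_m$ and $\mu'$ of $-(X_{m+1}+\dots+X_s)$ are both within $o(1)$ of $\omega^{*m}$. By the Cauchy--Schwarz inequality,
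\[\PP(X_1+\dots+X_s=0)\geq\sum_y\min(\mu(y),\mu'(y))^2\geq\frac1{2p}.\]
By invariance, each zero-sum tuple in $A_1\times\dots\times A_s$ corresponds to a different solution in $A$. By~\eqref{eq:bohr}, each $X_i$ takes any given value with probability at most
\[e^{d+1}(8d^{200}M)^{|\Gamma|}/p\leq e^{O(d^2/\lambda^2)}/p.\]
There are therefore at least $\exp(-O(d^{2+40\eps}))p^{s-1}$ solutions.
\end{proof}

The only property of $\ZZ/p\ZZ$ used above is that the coefficients are invertible, so Theorem~\ref{thm:count} also holds in every finite abelian group of order coprime to $c_1\cdots c_s$. Because of the compactness argument in Lemma~\ref{lem:base}, we obtain no explicit value for $C$. Our proof also leaves open whether there is a single equation with $R(N)=e^{-(\log N)^{1/2+o(1)}}N$.

\end{document}
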